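\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{question}[thmi]{Question}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pg}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}

\title{Dense orbits for automorphisms of affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an algebraic automorphism of a smooth rational complex affine variety which is mixing for the Euclidean topology, and so has dense orbits. The same method gives a tame automorphism of $\C^4$ for which Lebesgue almost every orbit escapes to infinity, while the closure of a Baire generic orbit misses only a volume $O(\log T)$ of the ball of radius $T$. It also gives a tame automorphism of $\C^4$ with exponential degree growth and no wandering point.
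\end{abstract}

\section*{Introduction}

Let $f$ be an automorphism of a complex affine variety. One of the main reasons for studying the degrees of the iterates $f^n$ is that they should govern the behaviour of orbits near infinity.

In the plane they do. By Friedland and Milnor \cite{FM}, an automorphism of $\C^2$ with bounded degrees is conjugate to a triangular map. Otherwise the degrees grow exponentially, an open set of points escapes to infinity, and the nonwandering set is compact. No orbit is dense in either case. An attracting basin at infinity is also the starting point of the theory of regular and weakly regular automorphisms of $\C^k$ (\cite{Sib}, \cite{GS}).

In higher dimension the degrees are now much better understood. Dang \cite{Dang} proved that for tame automorphisms of the affine quadric threefold they are bounded, linear or exponential. Dang and Favre \cite{DF} computed the exponential rate by means of a valuation at infinity for a large class of polynomial maps, and Hu \cite{Hu} excluded intermediate growth in general. This leaves the dynamical question: does an algebraic automorphism always push an open set to infinity when its degrees grow exponentially, or can it have a dense orbit?

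Transcendental automorphisms can have dense orbits. This is the generic behaviour among volume preserving holomorphic automorphisms of $\C^k$ (Forn\ae ss--Sibony \cite{FS}) and of many other Stein manifolds (Arosio--L\'arusson \cite{AL}). These proofs use infinitely many successive perturbations, and give nothing in bounded degree. We know of no earlier algebraic example on an affine variety of positive dimension.

\begin{thmi}\label{thm1}
There exist a smooth complex affine variety $X$ of positive dimension and an algebraic automorphism $f$ of $X$ which is topologically mixing: for any two nonempty Euclidean open sets $U,V\subset X$, one has
\[
f^n(U)\cap V\neq\emptyset\qquad\text{for all large } n .
\]
In particular, the points with dense forward orbit form a dense $G_\delta$ set. The variety $X$ is simply connected and contains an affine space as a Zariski dense open subset.
\end{thmi}

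On affine space itself we come close to a dense orbit. Let $D$ be a large integer and let $K$ be large compared with $D$. For $\delta\in\C^*$ put
\begin{gather*}
f_\delta(u,w,u',w')=\bigl(\delta u'+(u^2-2w^2)\Phi,\ \ w'+u+u^2\Phi,\ \ u,\ \ w\bigr),\\
\Phi=(u^3-1)\bigl(w^{DK}-(u^D+1)^K\bigr)^2 .
\end{gather*}
This is a triangular map followed by a permutation of the coordinates, hence a tame automorphism of $\C^4$. Its Jacobian is $\delta$, and $\deg(f_\delta^n)=(2DK+5)^n$.

\begin{thmi}\label{thm2}
Suppose that $\delta^2$ is a nonreal root of $4s^3-8s^2+6s-1$.
\begin{enumerate}
\item[(i)] For Lebesgue almost every $\zeta\in\C^4$, the norm of $f_\delta^n(\zeta)$ tends to infinity doubly exponentially fast.
\item[(ii)] There is a closed set $F\subset\C^4$ with
\[
\vol\bigl(\{\|\zeta\|\le T\}\setminus F\bigr)=O(\log T)
\]
such that the forward orbit of every point in a dense $G_\delta$ subset of $\C^4$ accumulates on all of $F$.
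\end{enumerate}
\end{thmi}

For comparison, the whole ball has volume of order $T^8$.

\begin{thmi}\label{thm3}
Every point of $\C^4$ is nonwandering for the automorphism $f_1$.
\end{thmi}

Degree growth is usually transferred to orbits through a Green function. Since a generic orbit in Theorems \ref{thm1} and \ref{thm2} returns infinitely often to a compact set, we obtain the following.

\begin{cori}
Let $f$ be the automorphism of Theorem \ref{thm1} or \ref{thm2}. Any locally bounded function $G$ satisfying $G\circ f=\lambda G$ with $\lambda>1$ vanishes on a dense $G_\delta$ set.
\end{cori}

Let us describe the proofs. Our maps are recurrences $\xi_{n+1}\approx\xi_{n-1}+\Psi(\xi_n)$, where $\Psi$ is the product of a scalar of very high degree and a quadratic map. The scalar makes orbits grow quickly, and the quadratic map acts chaotically on their directions. So, close to any escaping orbit, there are orbits which land very far out on a hypersurface $\{p(u)=0\}$ along which the scalar vanishes.

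An orbit can stay near this hypersurface while its coordinate $u$ follows any prescribed sequence of roots of $p$. Meanwhile the large coordinates perform a walk whose steps are chosen by these roots. We use this walk to join, near infinity, an orbit which is leaving to an orbit which is coming back.

It remains to find, in every open set, points which escape in the future and points which escape in the past. Expansion of volume gives the first kind and contraction gives the second. On $\C^4$ we cannot have both. For Theorem \ref{thm1} we let the recurrence be driven by an automorphism of a projective surface, in such a way that fibre volume is expanded over a dense stable curve and contracted over a dense unstable curve.

Several ingredients come from elsewhere. Following a sequence of roots is the anti-integrable limit of Aubry and Abramovici \cite{AA}, and steering a central coordinate by symbols is the idea behind the blenders of Bonatti and D\'iaz \cite{BD}. Dinh, Dujardin and Sibony \cite{DDS} showed that indeterminacy points at infinity can slow down the orbits of polynomial maps. The variety $X$ is built from Jouanolou's torsor \cite{Jou}, by a fibre product as in Danielewski's work on cancellation.

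We do not obtain a dense orbit on affine space. For the map of Theorem \ref{thm2}, it would be enough to know that the points escaping in the past are dense.

\begin{question}
Does some polynomial automorphism of $\C^k$, $k\geq 3$, have a dense orbit?
\end{question}

\subsection*{Structure of the paper}

The recurrences are defined in \S\ref{s1}. Their escaping orbits are studied in \S\ref{s2} and joined to one another in \S\ref{s3}. Theorems \ref{thm2} and \ref{thm3} are proved in \S\ref{s4}, and Theorem \ref{thm1} in \S\ref{s5}. A reader interested only in $\C^4$ may take $m=0$ below and ignore the variables $y$, $z$ and $b$.

\section{General facts and a class of recurrences}\label{s1}

All norms and balls are Euclidean.

\subsection{Polynomials}

Let $h\ne0$ be a polynomial of degree at most $D$ on $\C^r$, let $B$ be a ball, and let $tB$ be the concentric ball dilated by $t\ge1$. We use the Bernstein--Walsh inequality and the Remez inequality of \cite{BG}:
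\begin{equation}\label{remez}
\sup_{tB}|h|\le t^D\sup_B|h|,\qquad
\vol\Bigl\{\xi\in B:\ |h(\xi)|\le\varepsilon\sup_B|h|\Bigr\}\le 8r\,\varepsilon^{1/D}\vol B .
\end{equation}

\subsection{Quadratic maps}

For $\gamma\in\C^*$ set $Q_\gamma(u,w)=(\gamma(u^2-2w^2),u^2)$. Then $\|Q_\gamma(x)\|\asymp\|x\|^2$. In the coordinate $t=u/w$, this map acts on lines through the origin by
\[
L_\gamma(t)=\gamma(1-2/t^2).
\]
We call $\gamma$ \emph{admissible} if the Julia set of $L_\gamma$ is $\Pg^1$. In that case every nonempty open set is mapped onto $\Pg^1$ by all large iterates of $L_\gamma$. It is enough for this that the critical points $0$ and $\infty$ be strictly preperiodic. Both facts are in \cite[\S14, \S16]{Mil}.

\begin{lem}\label{adm}
The number $1$ is admissible. If $\delta$ is as in Theorem \ref{thm2}, then $1/\delta$ is admissible and $1<|\delta|^2<2$.
\end{lem}

\begin{proof}
Under $L_1$ we have $0\mapsto\infty\mapsto1\mapsto-1\mapsto-1$. Put $s=\delta^2$. Under $L_{1/\delta}$ we have $0\mapsto\infty\mapsto1/\delta\mapsto t$, where $t=(1-2s)/\delta\ne0$. The cubic equation can be written $(1-s)(1-2s)^2=s$, which says that $L_{1/\delta}(t)=-t$. As $L_{1/\delta}$ is even, $-t$ is fixed.

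The cubic is increasing on $\mathbb R$, and its real root $s_0$ lies in $(1/6,1/4)$. Hence $|s|^2=1/(4s_0)$ lies in $(1,3/2)$.
\end{proof}

\subsection{Walks}

\begin{lem}\label{walk}
Let $A$ be a finite subset of a Euclidean space whose convex hull contains $0$ in its interior. There are $\kappa,C_*>0$ with the following property. For any sequence $(e_j)_{j\ge0}$ with $\|e_{j+1}-e_j\|\le\kappa$, there is a sequence $(e'_j)$ such that $e'_0=e_0$, $e'_{j+1}-e'_j\in A$ and $\|e'_j-e_j\|\le C_*$ for all $j$.
\end{lem}

\begin{proof}
Choose $\kappa$ so that the convex hull contains the ball of radius $2\kappa$ about $0$. Given $d_j=e'_j-e_j$, take as next step an element $\alpha\in A$ with $\langle\alpha,d_j\rangle\le-2\kappa\|d_j\|$. Then $\|d_{j+1}\|^2\le\|d_j\|^2-2\kappa\|d_j\|+C$, with $C$ depending only on $A$. So $d_j$ stays bounded in terms of $A$.
\end{proof}

\subsection{The recurrences}\label{setting}

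Fix $m\ge0$ and put $r=3m+2$. We write a point of $\C^r$ as
\[
\xi=(u,w,y,z),\qquad y=(x^1,\dots,x^m),\quad x^k=(u^k,w^k)\in\C^2,\quad z\in\C^m .
\]
We also set $x^0=(u,w)$, $x=(u,w,y)$ and $\theta(y)=(u^k-w^k)_{1\le k\le m}$. The \emph{central part} of $\xi$ is $c=(w,y)\in\C^{2m+1}$.

Let $\cK$ be a compact space of parameters. For $b\in\cK$ we consider the automorphism $f_b(\xi,\xi')=(\xi^+,\xi)$ of $\C^{2r}$ defined by
\begin{equation}\label{rec}
\begin{aligned}
(u^+,w^+)&=(\delta u',\,w'+q_0(u))+p(u)P(\xi)^2\,Q_\gamma(u,w),\\
x^{k+}&=x'^k+q_k(u)+p(u)P(\xi)\,Q_1(x^k)\qquad(1\le k\le m),\\
z^+&=M(z)z'+v(z)+S(z)\bigl(w^az+p(u)^a\theta(y)\bigr).
\end{aligned}
\end{equation}
The data are subject to the following conditions.
\begin{enumerate}
\item[(H1)] The numbers $\gamma$ and $\gamma/\delta$ are admissible.
\item[(H2)] One has $p(u)=\pm(u^\nu-1)$ with $\nu\ge3$. The map $q=(q_0,\dots,q_m):\C\to\C^{2m+1}$ is polynomial, and $0$ is interior to the convex hull of its values at the roots of $p$.
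\item[(H3)] The matrices $M,S$ and the vector $v$ are polynomial in $z$, with coefficients continuous in $b$. For each $b$, $\det M$ is a nonzero constant and $\det S(0)\ne0$.
\item[(H4)] One has $P=h_1\cdots h_K$, where
\[
h_i=w^D+\alpha_iu^D+H_i(y)+g_i(z),\qquad 1+2^{D/2}\alpha_i\ne0 .
\]
Here $H_i$ is homogeneous of degree $D$, and $g_i$ is a polynomial with coefficients continuous in $b$ and with $g_i(0)\ne0$ for all $b$.
\item[(H5)] Put $\Lambda=\max_i|h_i|$. There are an integer $\sigma$ and a constant $\eta>0$ such that, for all $b$ and all large $\xi$, one has $\Lambda\ge\eta\|\xi\|$ and fewer than $\sigma$ of the numbers $|h_i|$ are smaller than $\eta\Lambda$.
\end{enumerate}
Let $D_0$ bound the degrees of $p,q,g_i,M,v,S,M^{-1},M^{-1}v$ and $M^{-1}S$. We require that
\begin{equation}\label{order}
a\ge20(m+1)D_0\ \text{ is even},\qquad D\ge4aD_0,\qquad K\ge K_0(m,\sigma,D),
\end{equation}
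where $K_0$ comes from the proofs of Lemmas \ref{growth} and \ref{steer}. It does not depend on $\cK$, on $\eta$, or on any coefficient.

These conditions are symmetric in time. Indeed, solving \eqref{rec} for $\xi'$ gives a recurrence of the same form, in which $(\delta,\gamma,p,q,M,v,S)$ is replaced by
\[
(1/\delta,\ \gamma/\delta,\ -p,\ -q,\ M^{-1},\ -M^{-1}v,\ -M^{-1}S).
\]
We call it the \emph{reversed recurrence}.

Let $\kappa$ and $C_*$ be given by Lemma \ref{walk} for the set $q(p^{-1}(0))$. They also work for its opposite. Put $\rho=C_*+4$.

\section{Estimates at infinity}\label{s2}

In this section we show that the forward images of any neighbourhood of an escaping point contain graphs lying far out across the hypersurface $\{p(u)=0\}$. All estimates are uniform in $b\in\cK$. We denote by $R_0$ a large constant which may depend on all the data.

\subsection{Good points}

Put $\beta=(4r+5)D$. We say that $\xi$ is \emph{good} for $b$ if $\|\xi\|\ge R_0$ and all the numbers
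\[
|p(u)|,\qquad |h_i(\xi)|\quad(1\le i\le K),\qquad \|x^k\|\quad(0\le k\le m)
\]
are at least $\|\xi\|^{-\beta}$.

\begin{lem}\label{growth}
Let $\xi$ be good, $R=\|\xi\|$, $\|\xi'\|\le2R$ and $R_+=\|\xi^+\|$.
\begin{enumerate}
\item[(i)] One has $\max(R,\|z^+\|)\le R_+^{1/(4D)}$, and $R_+^{1/3}\le\|x^{k+}\|\le R_+^{2/3}$ for $1\le k\le m$.
\item[(ii)] The image under $f_b$ of the ball of radius $\varepsilon R^{-2}$ about $(\xi,\xi')$ contains the ball of radius $\min(1,4\varepsilon)R_+^{-2}$ about $(\xi^+,\xi)$.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof $C$ denotes exponents depending only on $m,\sigma,D$. Multiplicative constants are absorbed in a factor $\Lambda=\Lambda(\xi)$ by taking $R_0$ large. In particular $R\le\Lambda^2$.

By (H5) and goodness, $\Lambda^{K-C}\le|P|\le\Lambda^K$. The terms of \eqref{rec} not involving $P$ are at most $\Lambda^C$. Therefore, for $K$ large,
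\[
\Lambda^{2K-C}\le\|x^{0+}\|\le\Lambda^{2K+C},\qquad
\Lambda^{K-C}\le\|x^{k+}\|\le\Lambda^{K+C}\ \ (k\ge1),\qquad
\|z^+\|\le\Lambda^C .
\]
This gives (i).

On the ball of radius $R_+^{-2}$ about $(\xi^+,\xi)$, the values of the $h_i$ at the second component have modulus at most $2\Lambda$. The reversed recurrence then shows that $\|df_b^{-1}\|\le\Lambda^{2K+C}\le R_+^{3/2}$ on this ball. Assertion (ii) follows because $R^{-2}R_+^{1/2}\ge4$.
\end{proof}

\subsection{Escaping orbits}

Given a sequence $(b_n)_{n\ge0}$ in $\cK$, we write $f^{(n)}=f_{b_{n-1}}\circ\dots\circ f_{b_0}$ and $(\xi_n,\xi_{n-1})=f^{(n)}(\xi_0,\xi_{-1})$. The point $(\xi_0,\xi_{-1})$ is \emph{escaping} if, for all large $n$, the point $\xi_n$ is good for $b_n$ and $\|\xi_{n-1}\|\le\|\xi_n\|$. By Lemma \ref{growth} one then has $\|\xi_{n+1}\|\ge\|\xi_n\|^2$ for large $n$. Put
\[
\cB_b=\{(\xi,\xi'):\ \|\xi'\|\le\|\xi\|\text{ and $\xi$ is not good for }b\}.
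\]

\begin{lem}\label{volume}
\begin{enumerate}
\item[(i)] The sets $\cB_b$ have bounded volume, and $\vol(\cB_b\cap\{\|\xi\|\ge T\})=O(1/T)$.
\item[(ii)] An unbounded orbit which lies in $\cB_{b_n}$ at time $n$ for only finitely many $n$ is escaping.
\item[(iii)] If $\liminf_n|\operatorname{Jac}f_{b_n}|>1$, then almost every point is escaping.
\end{enumerate}
\end{lem}

\begin{proof}
The polynomials $p$ and $h_i$ are bounded away from zero at the origin. By \eqref{remez}, for $T\ge R_0$ the points of the shell $T\le\|\xi\|\le2T$ which are not good have volume $O(T^{2r-\beta/D})$. The corresponding part of $\cB_b$ has volume $O(T^{4r-\beta/D})=O(T^{-5})$. Summing over dyadic shells gives (i).

An unbounded orbit satisfies $\|\xi_{n-1}\|\le\|\xi_n\|$ for arbitrarily large $n$. If such an $n$ comes after the last visit to the sets $\cB_{b_n}$, then $\xi_n$ is good and the inequality propagates by Lemma \ref{growth}. This proves (ii).

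Under the hypothesis of (iii), the preimages under $f^{(n)}$ of sets of bounded volume have summable volumes. Apply the Borel--Cantelli lemma to the sets $\cB_{b_n}$ and to each ball of integer radius, and use (ii).
\end{proof}

\subsection{Prescribing directions}

We say that $(\xi,\xi')$ is \emph{deep} in an open set $\Omega$ if $R=\|\xi\|\ge2R_0$, $\|\xi'\|\le R$, and $\Omega$ contains the ball of radius $R^{-2}$ about $(\xi,\xi')$.

For a tuple $t=(t^0,\dots,t^m)$ of lines through the origin of $\C^2$, let $\Sigma_t\subset\C^r$ be the linear subspace defined by the conditions $x^k\in t^k$. Put $L(t)=(L_\gamma(t^0),L_1(t^1),\dots,L_1(t^m))$.

\begin{lem}\label{steer}
Let $(\xi,\xi')$ be deep in $\Omega$ and $R=\|\xi\|$. Suppose that $\Sigma_t$ passes within $R^{-2}/4$ of $\xi$. Then there is a good point $\tilde\xi$ within $R^{-2}/2$ of $\xi$ such that $f_b(\tilde\xi,\xi')$ is deep in $f_b(\Omega)$ and has its first component in $\Sigma_{L(t)}$.
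\end{lem}

\begin{proof}
Take a ball $B$ of $\Sigma_t$ of radius $R^{-2}/8$, centred within $R^{-2}/4$ of $\xi$. Consider on $\Sigma_t$ the polynomials $p$ and $h_i$, and an isometric linear coordinate on each line $t^k$. Since $0\in\Sigma_t$, the first inequality of \eqref{remez} shows that each of them has supremum $\gtrsim R^{-3D}$ on $B$. By the second, there is $\hat\xi\in B$ at which all of them have modulus at least $R^{-4D}$. Their derivatives are $O(R^{D-1})$, so every point within $R^{-6D}$ of $\hat\xi$ is good.

Let $\ell_k$ be a linear form of norm one vanishing on the $k$-th line of $L(t)$. Put $\phi_0=\ell_0\circ Q_\gamma$ and $\phi_k=\ell_k\circ Q_1$ for $k\ge1$. At good points $|pP|$ and $|pP^2|$ are at least $\Lambda^{K-C}$. So, for $K$ large, the equations $\ell_k(x^{k+})=0$ take on this small ball the form
\begin{equation}\label{angles}
\phi_k(x^k)=\epsilon_k(\xi)\qquad(0\le k\le m),
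\end{equation}
with $\epsilon_k$ holomorphic and $|\epsilon_k|\le R^{-13D}$.

The quadratic form $\phi_k$ vanishes at $\hat x^k$ and has norm bounded below. Choose a unit vector $e_k$ with $|\phi_k(e_k)|\gtrsim1$. Then $\phi_k(\hat x^k+\tau e_k)=\phi_k(e_k)\,\tau(\tau-\tau_k)$ for some $\tau_k\in\C$. Put $\varrho=R^{-6D}/(m+1)$. On one of the two circles $|\tau|=\varrho$ and $|\tau|=\varrho/3$, this function has modulus $\gtrsim R^{-12D}$.

On the product of the $m+1$ discs bounded by the chosen circles, the left side of \eqref{angles} has positive topological degree at $0$. Subtracting the right side does not change this degree. So \eqref{angles} has a solution $\tilde\xi$. Its image is deep by Lemma \ref{growth} with $\varepsilon=1/4$.
\end{proof}

\subsection{Gates}

\begin{defi}
A \emph{gate of height $T$} is a set $\{(\xi,\Gamma(\xi)):\|\xi-\xi^*\|\le\rho\}\subset\C^{2r}$, with $\Gamma$ continuous, such that for some $\xi^\flat\in\C^r$:
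\begin{enumerate}
\item[(a)] $u^*=0$ and $z^*=0$;
\item[(b)] $\Gamma$ takes its values within $1/2$ of $\xi^\flat$, and $\|\xi^\flat\|\le|w^*|^{1/4}$;
\item[(c)] the central parts $c^*$ and $c^\flat$ both satisfy $|w|\ge T(1+\|y\|)$.
\end{enumerate}
\end{defi}

\begin{prop}\label{gates}
Let $\Omega\subset\C^{2r}$ be an open set containing an escaping point for the sequence $(b_n)$. For any $T$, the set $f^{(n)}(\Omega)$ contains a gate of height $T$ for all large $n$.
\end{prop}

\begin{proof}
\textbf{Step 1}: reaching the right direction.

By Lemma \ref{growth}(ii), the escaping orbit is deep in $f^{(n_0)}(\Omega)$ at some time $n_0$. The tuples $t$ to which Lemma \ref{steer} applies at that time contain a nonempty open set. By (H1) and Lemma \ref{adm}, for every large $j$ one of them satisfies $L^j(t)=(\sqrt2,1,\dots,1)$. Apply Lemma \ref{steer} $j$ times. For every large $n$ we obtain a point $(\xi,\xi')$ deep in $f^{(n)}(\Omega)$, with $R=\|\xi\|\to\infty$ as $n\to\infty$, and with
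\[
u=\sqrt2\,w,\qquad\theta(y)=0,\qquad R^{1/3}\le\|x^k\|\le R^{2/3}\ \ (k\ge1),\qquad\|z\|,\|\xi'\|\le R^{1/(4D)} .
\]
The inequalities come from Lemma \ref{growth}(i). From now on $\xi'$ is fixed, $b=b_n$, and $\xi$ varies by less than $R^{-2}$. Then $|w|\asymp R$, $|p(u)|\asymp R^\nu$ and, by (H4), $|h_i|\asymp R^D$. The functions $g_i$, $Mz'$, $v$, $S$ and their derivatives are $O(R)$.

\smallskip
\textbf{Step 2}: making $u^+$ and $z^+$ vanish.

By \eqref{remez} we can move $z$ by at most $R^{-2}/4$ so that $|\det S(z)|\gtrsim R^{-3mD_0}$. Then $\|S(z)^{-1}\|\le R^{a/4}$. The conditions $u^+=0$ and $z^+=0$ read
\[
u-\sqrt2\,w=\frac{-\delta u'}{\gamma\,pP^2\,(u+\sqrt2\,w)},\qquad
\theta(y)=-p^{-a}\bigl(w^az+S^{-1}(Mz'+v)\bigr).
\]
Let $u,u^1,\dots,u^m$ vary by at most $R^{-3}$ and fix the other coordinates. Both right sides are $o(R^{-3})$, so Brouwer's theorem gives a solution $\xi^\flat$. Define $\xi^*$ by $f_b(\xi^\flat,\xi')=(\xi^*,\xi^\flat)$, and put $d=2KD+\nu+2$. We have
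\[
|w^*|\asymp R^d,\qquad\|y^*\|=O(R^{d-KD}),\qquad|w^\flat|\asymp\|\xi^\flat\|\asymp R,\qquad\|y^\flat\|=O(R^{2/3}).
\]
So $\xi^*$ and $\xi^\flat$ satisfy the conditions imposed on them in the definition of a gate when $R$ is large.

\smallskip
\textbf{Step 3}: inverting $\xi\mapsto\xi^+$.

Write $x=x^\flat+R^{-D/3}\mathbf x$ and $z=z^\flat+R^{-a/2}\mathbf z$, with $(\mathbf x,\mathbf z)$ in the unit ball. We estimate $\xi^+-\xi^*$ uniformly as $R\to\infty$.

Consider the homogeneous map of degree $d$
\[
G(u,w)=\pm u^\nu\prod_i(w^D+\alpha_iu^D)^2\;Q_\gamma(u,w),
\]
with the sign of $p$. Its differential at $(\sqrt2,1)$ is invertible, because the scalar factor does not vanish there and $\sqrt2$ is not critical for $L_\gamma$. We have $pP^2Q_\gamma=E\,G$, where the scalar $E$ satisfies $E=1+o(1)$, $\partial_xE=o(R^{-1})$ and $\partial_zE=O(R^{1-D})$. Hence
\[
x^{0+}-x^{0*}=(w^\flat)^{d-1}R^{-D/3}\bigl(dG_{(\sqrt2,1)}\,\mathbf x^0+o(1)\bigr).
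\]

The relative variation of $pP$ is $O(R^{-1-D/3})$, and $\|x^k\|=o(R)$ for $k\ge1$. So, for $k\ge 1$,
\[
x^{k+}-x^{k*}=(pP)(\xi^\flat)\,w^{k\flat}\,R^{-D/3}\bigl((dQ_1)_{(1,1)}\,\mathbf x^k+o(1)\bigr),
\]
and $(dQ_1)_{(1,1)}$ is invertible.

Finally, the vector $w^az+p^a\theta(y)$ is $O(R^{a/4+1})$ at $\xi^\flat$ by Step 2. Since $D\ge4a\nu$, its variation is $(w^\flat)^aR^{-a/2}\mathbf z+O(R^{-1})$. The variations of $S$, $Mz'$ and $v$ are $O(R^{1-a/2})$. Therefore
\[
z^+=(w^\flat)^aR^{-a/2}S(z^\flat)\,\mathbf z+O(R)=(w^\flat)^aR^{-a/2}S(z^\flat)\bigl(\mathbf z+o(1)\bigr).
\]

Thus $\xi^+-\xi^*=A_R\,\Psi_R(\mathbf x,\mathbf z)$, where $A_R$ is linear with $\|A_R^{-1}\|\to0$, and the holomorphic maps $\Psi_R$ converge uniformly on the unit ball to a linear isomorphism. For large $R$, the map $\xi\mapsto\xi^+$ therefore has a holomorphic inverse branch $\Gamma$ on the closed ball of radius $\rho$ about $\xi^*$, with values in our neighbourhood of $\xi^\flat$. Its graph is a gate contained in $f^{(n+1)}(\Omega)$.
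\end{proof}

\section{Joining two gates}\label{s3}

\begin{prop}\label{join}
There is $T>0$ with the following property. Let $\Gamma$ and $\tilde\Gamma$ define gates of height $T$. For every large even $N$ and all $b_1,\dots,b_N\in\cK$, there are $\xi_0,\dots,\xi_{N+1}\in\C^r$ such that
\[
\xi_0=\Gamma(\xi_1),\qquad\xi_{N+1}=\tilde\Gamma(\xi_N),\qquad
f_{b_n}(\xi_n,\xi_{n-1})=(\xi_{n+1},\xi_n)\quad(1\le n\le N).
\]
\end{prop}

\begin{proof}
Implied constants do not depend on $T$, on $N$ or on the gates. A tilde marks the data of the second gate.

\smallskip
\textbf{Step 1}: a model orbit.

Join $c^\flat$ to $\tilde c^*$ inside the cone $\{\|y\|\le|w|/T\}$ as follows. Move radially at speed $\kappa$ out to the sphere of radius $N^{3/4}$. Move along this sphere to the ray through $\tilde c^*$, and wait there. Then come back radially at speed $\kappa$. The path has length $O(N^{3/4})$, so for large $N$ it can be traversed in exactly $N/2$ steps of length at most $\kappa$. Join $\tilde c^\flat$ to $c^*$ in the same way.

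Apply Lemma \ref{walk} to the first path with the steps $q(p^{-1}(0))$, and call the result $C_0,C_2,\dots,C_N$. Apply it to the second path with the opposite steps, and call the result $C_{N+1},C_{N-1},\dots,C_1$. We obtain roots $\omega_1,\dots,\omega_N$ of $p$ such that
\[
C_{n+1}=C_{n-1}+q(\omega_n),\qquad C_0=c^\flat,\quad C_{N+1}=\tilde c^\flat,\qquad
\|C_1-c^*\|,\ \|C_N-\tilde c^*\|\le C_* .
\]
Let $W_n$ be the modulus of the coordinate $w$ of $C_n$. By construction $W_n\gtrsim T$ and
\begin{equation}\label{sum}
\sum_{n=1}^NW_n^{-3/2}=O\bigl(T^{-1/2}+N^{-1/8}\bigr).
\end{equation}

\textbf{Step 2}: a true orbit.

Let $\mathcal C$ be the compact convex set of all $(\xi_1,\dots,\xi_N)$ such that
\[
|u_n-\omega_n|\le W_n^{-2KD-3/2},\qquad\|z_n\|\le W_n^{-1},\qquad\|c_n-C_n\|\le1 .
\]
Since $\rho=C_*+4$, we may set $\xi_0=\Gamma(\xi_1)$ and $\xi_{N+1}=\tilde\Gamma(\xi_N)$ on $\mathcal C$. For $1\le n\le N$ we have $\|y_n\|=O(W_n/T)$, so $|P(\xi_n)|\asymp W_n^{KD}$ if $T$ is large. Moreover $u_{n\pm1}$ and $z_{n\pm1}$ are $O(W_n^{1/4})$. At the two ends this is condition (b), and elsewhere these quantities are bounded.

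The recurrence at time $n$ is equivalent to the three equations
\begin{align}
p(u_n)&=\frac{u_{n+1}-\delta u_{n-1}}{\gamma P(\xi_n)^2(u_n^2-2w_n^2)},\label{equ}\\
z_n&=w_n^{-a}\Bigl(S(z_n)^{-1}\bigl(z_{n+1}-M(z_n)z_{n-1}-v(z_n)\bigr)-p(u_n)^a\theta(y_n)\Bigr),\label{eqz}\\
c_{n+1}&=c_{n-1}+q(\omega_n)+\epsilon_n,\label{eqc}
\end{align}
where
\[
\epsilon_n=q(u_n)-q(\omega_n)+p(u_n)P(\xi_n)\bigl(P(\xi_n)u_n^2,\ Q_1(x_n^1),\dots,Q_1(x_n^m)\bigr).
\]
On $\mathcal C$ the matrices $S(z_n)^{-1}$ are bounded, by (H3), and $\epsilon_n=O(W_n^{-3/2})$.

We define a continuous map on $\mathcal C$ by giving new values to $u_n$, $z_n$ and $c_n$.
\begin{itemize}
\item The new $u_n$ is the point near $\omega_n$ at which $p$ equals the right side of \eqref{equ}. It lies within $O(W_n^{-2KD-7/4})$ of $\omega_n$.
\item The new $z_n$ is the right side of \eqref{eqz}. It is $O(W_n^{1/4-a})$.
\item The new $c_n$ is obtained by summing \eqref{eqc} with the old values of the $\epsilon_j$, forwards from $c_0$ if $n$ is even and backwards from $c_{N+1}$ if $n$ is odd. By (b) and \eqref{sum}, it lies within $1/2+O(T^{-1/2}+N^{-1/8})$ of $C_n$.
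\end{itemize}
For $T$ and $N$ large this map sends $\mathcal C$ into itself. It has a fixed point by Brouwer's theorem, and a fixed point is the required orbit.
\end{proof}

\section{Proof of Theorem \ref{thm2} and Theorem \ref{thm3}}\label{s4}

The map $f=f_\delta$ has the form \eqref{rec}, with $\cK$ a point and
\[
m=0,\quad\gamma=1,\quad p=u^3-1,\quad q_0=u,\quad h_j=w^D-e^{2\pi ij/K}(u^D+1).
\]
Conditions (H2)--(H4) are clear. Condition (H5) holds with $\sigma=2$, since any two of the $h_j$ span $w^D$ and $u^D+1$. Lemma \ref{adm} gives (H1) for both theorems.

We say that a point \emph{escapes in the past} if, after exchanging $\xi$ and $\xi'$, it is escaping for the reversed recurrence.

\begin{lem}\label{connect}
If an open set $U$ contains an escaping point and an open set $V$ contains a point escaping in the past, then $f^n(U)\cap V\ne\emptyset$ for all large $n$.
\end{lem}

\begin{proof}
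Take $T$ from Proposition \ref{join}. By Proposition \ref{gates}, for large $n_1$ the set $f^{n_1}(U)$ contains a gate of height $T$. For large $n_2$ the same is true of $f^{-n_2}(V)$ with its two factors exchanged. Proposition \ref{join} gives $f^{n_1+N+n_2}(U)\cap V\ne\emptyset$ for all large even $N$. Two consecutive values of $n_1$ cover both parities.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

Since $|\delta|>1$, almost every point is escaping by Lemma \ref{volume}(iii). This proves (i).

Let $F$ be the closure of the set of points escaping in the past. If an open ball $V$ meets $F$, then $\bigcup_{n\ge n_0}f^{-n}(V)$ is open and dense for every $n_0$, by Lemma \ref{connect}. Intersect these sets over all $n_0$ and all such balls with rational centre and radius. We get a dense $G_\delta$ set of points whose orbits accumulate on all of $F$.

It remains to bound the volume of the set of points $\zeta=(\xi_0,\xi_{-1})$ of norm at most $T$ which do not escape in the past. Let $\cB'$ be the image of $\cB$ under the exchange of factors. Let $j\ge0$ be the first integer such that either $\|\xi_{-j-1}\|\ge\|\xi_{-j}\|$ or $\xi_{-j}$ is not good. For $1\le l<j$, Lemma \ref{growth} gives $\|\xi_{-l+1}\|\ge\|\xi_{-l}\|^2\ge R_0^2$. Hence $j$ exists and $j\le1+\log_2\log T$.

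If $\|\xi_{-j-1}\|<\|\xi_{-j}\|$, then $f^{-j}(\zeta)\in\cB$. Otherwise, as $\zeta$ does not escape in the past, there is a first $l\ge0$ such that $\xi_{-j-1-l}$ is not good. Then $f^{-j-l}(\zeta)\in\cB'$, and $\|\xi_{-j-1-l}\|\ge R_0^{2^l}$ if $l\ge1$.

The map $f$ multiplies volumes by $|\delta|^2<2$. By Lemma \ref{volume}(i), the volume in question is at most a constant times
\[
\sum_{j\le1+\log_2\log T}2^j\Bigl(1+\sum_{l\ge1}2^lR_0^{-2^l}\Bigr)=O(\log T).
\]
This proves (ii). \qed

\subsection{Proof of Theorem \ref{thm3}}

Suppose that $U\neq\emptyset$ is open and that the sets $f^n(U)$, $n\in\Z$, are pairwise disjoint. Since $f_1$ preserves volume, every set $A$ of finite volume satisfies
\[
\sum_{n\in\Z}\vol(U\cap f^{-n}A)=\sum_{n\in\Z}\vol(f^nU\cap A)\le\vol A .
\]
So the full orbit of almost every point of $U$ visits $\cB$, $\cB'$ and each ball only finitely often. By Lemma \ref{volume}(ii), such a point is escaping and escapes in the past. Lemma \ref{connect} with $V=U$ gives a contradiction. \qed

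\section{Proof of Theorem \ref{thm1}}\label{s5}

\subsection{The base}

Let $A=(\C/\Z[i])^2$. Blow up its sixteen points of order at most $2$, and let $Y$ be the quotient of the resulting surface by multiplication by $i$. This is a smooth projective rational surface; see \cite{CF} for these Kummer examples. The matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ induces an automorphism $g$ of $Y$. In suitable linear coordinates on the universal cover of $A$, it is given by
\[
(s,t)\mapsto(\mu^{-1}s,\mu t),\qquad\mu=\tfrac{3+\sqrt5}2 .
\]
The two axes have irrational real slopes, so each has dense image in $A$, and hence in $Y$.

Let $E\simeq\Pg^1$ be the curve in $Y$ lying over the origin, with coordinate $t/s$. It contains two fixed points: $b_+$, where $t/s=0$, and $b_-$, where $t/s=\infty$. Local equations of $E$ at these points are $s^4$ and $t^4$. Since $E$ is invariant, $g$ lifts to the total space of the line bundle $\mathcal L=\cO_Y(-E)$. The lift multiplies the fibre over $b_\pm$ by $\mu^{\pm4}$.

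\subsection{The variety}

Embed $Y$ in $\Pg^l$. Let $J_0$ be the set of pairs $(b,H)$, where $b\in Y$ and $H$ is a hyperplane not containing $b$. It is the complement of an ample divisor in $Y\times\check\Pg^l$, so it is affine. It is a torsor over $Y$ under the vector bundle $\mathcal V_0=\Omega^1_{\Pg^l}|_Y$. The dual of $\mathcal V_0$ is globally generated, so for some $m$ there is an exact sequence of vector bundles
\begin{equation}\label{seq}
0\to\mathcal V_0\to\cO_Y^{m-1}\to\mathcal V_1\to0 .
\end{equation}
Let $\pi:J\to Y$ be the fibre product of $J_0$ with the total space of $\mathcal V_1\oplus\mathcal L$. The variety $J$ is smooth and affine. It is a torsor under the bundle $\mathcal V=\mathcal V_0\oplus\mathcal V_1\oplus\mathcal L$ of rank $m$. We define
\[
X=\{(j,j')\in J\times J:\ \pi(j)=g(\pi(j'))\}\times\C^{2m+2}\times\C^{2m+2}.
\]
This variety is affine. The map $\Pi(j,j',x,x')=\pi(j)$ makes it a torsor under a vector bundle over $Y$. So $X$ is smooth and simply connected. The rational surface $Y$ contains a Zariski open copy of $\C^2$, over which the torsor is trivial. Thus $X$ contains an affine space as a Zariski dense open subset.

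\subsection{The automorphism}

On an affine variety, torsors under vector bundles have sections and exact sequences of vector bundles split. So there are morphisms $s_\pm:J\to J$ with $\pi\circ s_\pm=g^{\pm1}\circ\pi$. Likewise, splittings of the pullbacks of \eqref{seq} give isomorphisms
\[
\Theta_\pm:(g^{\pm1}\pi)^*\mathcal V\longrightarrow\cO_J^{m-1}\oplus(g^{\pm1}\pi)^*\mathcal L .
\]
Put
\[
M=\Theta_+^{-1}\circ(\mathrm{id}\oplus g^2)\circ\Theta_-:\ (g^{-1}\pi)^*\mathcal V\longrightarrow(g\pi)^*\mathcal V .
\]
At a point over $b_+$ or $b_-$, the maps $\Theta_+$ and $\Theta_-$ come from two splittings of the same exact sequence of vector spaces. They therefore differ by a unipotent map, and
\begin{equation}\label{det}
\det M=\mu^{\pm8}\quad\text{over }b_\pm .
\end{equation}

Choose an affine open set $Y_1\ni b_+,b_-$ and a trivialization $\pi^{-1}(Y_1)\simeq Y_1\times\C^m$ of the affine bundle $J$, with coordinates $(b,z)$. Put $Y_2=Y_1\cap gY_1\cap g^{-1}Y_1$. Over $\pi^{-1}(Y_2)$, the bundle $(g\pi)^*\mathcal V$ has an induced frame $e_1,\dots,e_m$. Choose a regular function $\chi$ on $J$ which vanishes outside $\pi^{-1}(Y_2)$ but not at the points $(b_\pm,0)$. After replacing $\chi$ by a power, the sections $\chi e_k$ and $\chi z_ke_k$ extend to $J$.

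Since $\pi^{-1}(Y_2)$ is closed in the affine variety $J\times Y_2$, there are finitely many regular functions $\psi_1=1,\psi_2,\dots$ on $J$ such that each $z_k$ is a linear combination of them with coefficients in $\cO(Y_2)$.

Take $\delta=\gamma=1$, $\nu=4m+3$ and $p=u^\nu-1$. Let $q$ be a polynomial map sending the roots of $p$ to the vertices of a nondegenerate real simplex centred at $0$ in $\C^{2m+1}$. Let $\varphi_0,\dots,\varphi_{\sigma-1}$ be the list formed by $w^D$, $u^D$, the $D$-th powers of the coordinates of $y$, and the functions $\psi_k$, in this order. The integers $m$, $\sigma$ and $D_0$ do not depend on $a$, $D$ or $K$, so we can choose the latter as in \eqref{order}. Set
\[
h_i=\sum_{k=0}^{\sigma-1}\tau_i^k\varphi_k\quad(1\le i\le K),\qquad P=h_1\cdots h_K ,
\]
where the $\tau_i\in\C$ are distinct. Excluding finitely many values of the $\tau_i$, we may assume that the nonvanishing conditions of (H4) hold at $b_+$ and $b_-$.

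Define $f(j,j',x,x')=(j^+,j,x^+,x)$, where $x^+$ is given by the first two lines of \eqref{rec} and
\[
j^+=s_+(j)+M(j)\bigl(j'-s_-(j)\bigr)+\chi\sum_{k=1}^m\bigl(w^az_k+p(u)^a\theta_k(y)\bigr)e_k .
\]
All terms are regular. These equations can be solved regularly for $(j',x')$, so $f$ is an automorphism of $X$. It satisfies $\Pi\circ f=g\circ\Pi$.

Let $Y_3\subset Y_2$ be the Zariski open set on which $\chi(b,0)\ne0$ and the nonvanishing conditions of (H4) hold. It contains $b_+$ and $b_-$. Over any compact set $\cK\subset Y_3$, the maps induced by $f$ between fibres have the form \eqref{rec}, with $S=\chi\cdot\mathrm{id}$, and satisfy (H1)--(H4). By Vandermonde's formula, the $\varphi_k$ are linear combinations of any $\sigma$ of the $h_i$. Moreover $\max_k|\varphi_k|\gtrsim\|\xi\|$ over $\cK$. So (H5) holds too. The Jacobian of $f_b$ is $\pm\det M$.

\subsection{Mixing}

Let $U,V\subset X$ be nonempty open sets. By density of the two axes, there are $s_0,t_0\in\C^*$ such that the point $b$ with coordinates $(s_0,0)$ lies in $\Pi(U)$ and the point $b'$ with coordinates $(0,t_0)$ lies in $\Pi(V)$. The set $E\setminus Y_3$ is finite. After a small change of $s_0$, the compact set
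\[
Z=\{b_+,b_-\}\cup\{\mu^kt_0/s_0:\ k\in\Z\}\subset E
\]
is therefore contained in $Y_3$. Let $\cK\subset Y_3$ be a compact neighbourhood of $Z$.

Replacing $U$ by a forward image and $V$ by a backward image makes $s_0$ and $t_0$ as small as we wish, without changing $Z$. We may thus assume that $\cK$ contains the forward orbit of $b$, the backward orbit of $b'$, and all the points
\[
g^k(b^{(n)})=(\mu^{-k}s_0,\ \mu^{k-n}t_0),\quad0\le k\le n,\qquad\text{where }b^{(n)}=(s_0,\mu^{-n}t_0).
\]
Let $T$ be given by Proposition \ref{join} for $\cK$.

The forward orbit of $b$ converges to $b_+$. By \eqref{det} and Lemma \ref{volume}(iii), the open subset $U\cap\Pi^{-1}(b)$ of the fibre contains an escaping point. By Proposition \ref{gates}, for all large $n_1$ the fibre of $f^{n_1}(U)$ over $g^{n_1}(b)$ contains a gate of height $T$.

The backward orbit of $b'$ converges to $b_-$, where the reversed recurrence has Jacobian of modulus $\mu^8$. So the same argument applies to it. For large $n_2$, the fibre of $f^{-n_2}(V)$ over $g^{-n_2}(b')$ contains a gate of height $T$ with its two factors exchanged.

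Fix such $n_1$ and $n_2$. As $n\to\infty$ we have
\[
g^{n_1}(b^{(n)})\to g^{n_1}(b),\qquad g^{n-n_2}(b^{(n)})\to g^{-n_2}(b').
\]
Gates are compact, and the sets $f^{n_1}(U)$ and $f^{-n_2}(V)$ are open. So, for large $n$, the same two gates, read in our trivialization, lie in the fibres of these sets over $g^{n_1}(b^{(n)})$ and $g^{n-n_2}(b^{(n)})$.

If $N=n-n_1-n_2$ is even and large, Proposition \ref{join} joins them along the orbit of $b^{(n)}$. Hence $f^n(U)\cap V\ne\emptyset$. Replacing $n_1$ by $n_1+1$ covers the other parity. So $f$ is topologically mixing, and the assertion on dense orbits follows from Baire's theorem. \qed

\end{document}
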